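\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),font=\normalfont}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\P{\mathbb P}
\def\F{\mathbb F}
\def\LL{\mathbb L}
\def\OO{\mathcal O}
\def\fS{\mathfrak S}
\def\fA{\mathfrak A}
\def\m{\mathfrak m}
\def\K{\mathrm K}
\def\Var{\mathrm{Var}}
\def\VF{\mathrm{VF}}
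\def\SB{\mathrm{SB}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Vol}{Vol}

\title{Symmetric powers and the motivic zeta function of a retract rational variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective complex sevenfold $X$ which is retract rational and whose symmetric powers have algebraically independent classes in the Grothendieck ring of varieties modulo the affine line. Kapranov's zeta function of $X$ is therefore irrational modulo $\LL$, even though every $\Sym^nX$ is retract rational and so carries no cohomological obstruction to stable rationality.
For the proof, we show that the motivic volume commutes with symmetric powers, and we extract a motivic measure from the Picard lattice of the maximal rationally connected fibration. The resulting specialization of the zeta function is
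\[
(1-z)^{-3}\Bigl(1+\sum_{n\geq 1}(n+1)y_nz^n\Bigr)^{-1},
\]
where the $y_n$ are independent variables. We also show that distinct products of symmetric powers of $X$ do not become stably birational after multiplication by any variety.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article is about the stable birational types of the symmetric powers $\Sym^nX$ of a complex variety $X$. We show that they can be as independent as possible even when $X$ is retract rational: they satisfy no polynomial relation, and no multiplicative relation appears after taking the product with an auxiliary variety. In particular, Kapranov's rationality question for the motivic zeta function has a negative answer modulo $\LL$ already for retract rational varieties.

Let $\K_0(\Var_\C)$ be the Grothendieck ring of complex varieties and $\LL$ the class of the affine line. Kapranov \cite{Kap} proved that the series
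\[
\zeta_X(z)=\sum_{n\geq 0}[\Sym^nX]z^n\in\K_0(\Var_\C)[[z]]
\]
is rational when $X$ is a curve, and raised the question of its rationality in general. Larsen and Lunts \cite{LL1,LL2} identified $\K_0(\Var_\C)/\LL$ with the monoid ring $\Z[\SB_\C]$ of stable birational types, and used this quotient to show that $\zeta_X$ is irrational for surfaces of nonnegative Kodaira dimension. For $X$ smooth and projective, the reduction of $\zeta_X$ modulo $\LL$ is the generating series of the stable birational types of the $\Sym^nX$ (Theorem~\ref{thm:shein}). It equals $(1-z)^{-1}$ if $X$ is stably rational.

Symmetric powers have so far been told apart by means of differential forms and unramified cohomology classes, which also reflect the size of the Chow group of zero-cycles. Since $\Sym^nX$ parametrizes effective zero-cycles, it is natural to ask whether $\zeta_X$ is rational modulo $\LL$, or even whether $\Sym^nX$ is stably rational for large $n$, once $X$ is rationally connected with universally trivial $\mathrm{CH}_0$. The sharpest test is provided by the \emph{retract rational} varieties of Saltman \cite{Sal}, i.e., those having a dense open subset whose identity map factors through an open subset of an affine space. Their symmetric powers are again retract rational (Lemma~\ref{lem:sym-retract}), so all obstructions of this kind vanish for all $n$. Our first result answers both questions in the negative.

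\begin{theorem}[Algebraic independence, Theorem~\ref{thm:independence}]\label{intro:main}
There is a smooth projective retract rational complex variety $X$ of dimension $7$ such that the classes $[\Sym^nX]$, $n\geq 1$, are algebraically independent over $\Z$ in $\K_0(\Var_\C)/\LL$. In particular, the varieties $\Sym^nX$, $n\geq 0$, are pairwise not stably birational.
\end{theorem}

\begin{corollary}[Irrationality, Corollary~\ref{cor:irrational}]
There is a homomorphism from $\K_0(\Var_\C)/\LL$ to a field which takes $\zeta_X(z)$ to a power series that is not rational, nor even algebraic.
\end{corollary}

The monoid $\SB_\C$ is not cancellative \cite{Poo}, so Theorem~\ref{intro:main} leaves room for relations that hold only after multiplication by another variety. Our second result excludes these.

\begin{theorem}[Independence up to cancellation, Theorem~\ref{thm:cancellation}]\label{intro:cancel}
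For the same $X$, let $Y$ be any complex variety and let $(a_n)_{n\geq1}$ and $(b_n)_{n\geq1}$ be finitely supported sequences of nonnegative integers. If
\[
Y\times\prod_n(\Sym^nX)^{a_n}\quad\text{and}\quad Y\times\prod_n(\Sym^nX)^{b_n}
\]
are stably birational, then $a_n=b_n$ for all $n$. In particular, $X\times Y$ is never stably birational to $Y$.
\end{theorem}

The variety $X$ belongs to a pencil defined over $\overline\Q$, and any member with transcendental parameter will do. We study it by letting the parameter tend to zero. Let $K$ be the field of complex Puiseux series. The motivic volume of Hrushovski--Kazhdan \cite{HK} and Nicaise--Shinder \cite{NS} is a ring homomorphism $\Vol\colon\K_0(\Var_K)\to\K_0(\Var_\C)$, which is computed on semistable models. Symmetric powers of a semistable model are no longer semistable, but the following theorem makes it unnecessary to resolve them.

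\begin{theorem}[Volume of symmetric powers, Theorem~\ref{thm:volume}]\label{intro:volume}
For every $a\in\K_0(\Var_K)$, we have $\Vol(\zeta_a(z))=\zeta_{\Vol(a)}(z)$.
\end{theorem}

The special fiber of our pencil has two components, whose intersection is fibered in toric varieties over a K3 surface $M$. The $n$th symmetric power of this intersection is fibered over $\Sym^nM$, and the monodromy group acting on the Picard lattice of its fibers is the wreath product of $\fS_5$ by $\fS_n$. We define stable birational invariants that single out these groups one at a time.

\begin{theorem}[Additive invariants, Theorem~\ref{thm:additive} and Proposition~\ref{prop:K3}]\label{intro:additive}
There are homomorphisms of monoids $\nu_1,\nu_2,\dotsc\colon\SB_\C\to(\Z,+)$ with the following property. Let $D\to M$ be a rationally connected fibration over a K3 surface whose Picard lattice $P$ is inflated from a quotient $\fS_5$ of $\Gal_{\C(M)}$. Then
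\[
\nu_m(\Sym^nD)=\begin{cases}\lambda(P)&\text{if $m=n$,}\\0&\text{otherwise,}\end{cases}
\]
where $\lambda(P)$ is an integer defined by Tate cohomology.
\end{theorem}

For the norm-one torus of a quintic extension with Galois group $\fS_5$ we find $\lambda(P)=1$, although this torus is retract rational. Combining Theorems~\ref{intro:volume} and~\ref{intro:additive}, we obtain a ring homomorphism $\Phi$ with
\[
\Phi(\zeta_X(z))=(1-z)^{-3}\Bigl(1+\sum_{n\geq 1}(n+1)y_nz^n\Bigr)^{-1}\in\Z[y_1^{\pm1},y_2^{\pm1},\dotsc][[z]],
\]
and Theorems~\ref{intro:main} and~\ref{intro:cancel} are deduced from this formula.

\begin{remark}
Our measure sends $\LL$ to zero, so it says nothing about $\zeta_X$ after inverting $\LL$. The argument also needs a transcendental parameter, and we do not know the smallest dimension in which Theorem~\ref{intro:main} holds.
\end{remark}

\subsection*{Related work}

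The closest precedent for our construction is due to Gong, Liang, and Xu \cite{GLX}, who found a retract rational complex sixfold that is not stably rational. It is fibered over a rational surface, its generic fiber is birational to a retract rational four-dimensional torus, and its irrationality is detected by the motivic volume. Our sevenfold has the same shape, with one more dimension in the base to make room for a K3 surface. What we add is control over all symmetric powers and over products with arbitrary varieties.

On the side of symmetric powers, Litt \cite{Lit} showed that their stable birational types need not stabilize for surfaces, while Koll\'ar \cite{Kol18} showed that they are periodic for Severi--Brauer varieties. The preprint \cite[Section 14.5]{HB} builds additive stable birational invariants from divided powers of cohomology classes and applies the resulting motivic measures to symmetric powers. We use our invariants in the same way, but ours do not come from cohomology classes on $X$. Both arguments rely on a theorem of Shein on the singularities of symmetric powers, of which we include a proof.

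The use of Picard lattices modulo permutation lattices goes back to Manin, Voskresenski\u\i, and Colliot-Th\'el\`ene--Sansuc \cite{CTS1}. That the generic quintic norm-one torus is not stably rational is classical \cite{EM,LeB}, and $\lambda$ is a numerical form of this obstruction.

\subsection*{Conventions and notation}

All fields over which we take schemes have characteristic zero. A variety is a geometrically integral quasi-projective scheme over a field, and ``rationally connected'' is meant geometrically. We write $\Gal_F$ for the absolute Galois group of $F$, and $\overline V$ for the base change of an $F$-variety $V$ to an algebraic closure.

For $k$ algebraically closed, $\SB_k$ is the monoid of stable birational types $\{Z\}$ of $k$-varieties under the product. We identify $\K_0(\Var_k)/\LL$ with $\Z[\SB_k]$ by the isomorphism of \cite{LL1}, which sends $[Z]$ to $\{Z\}$ when $Z$ is smooth and projective. The symbol $\equiv$ denotes congruence modulo $\LL$. The zeta function extends to a homomorphism $a\mapsto\zeta_a(z)$ from the additive group of $\K_0(\Var_k)$ to the multiplicative group $1+z\K_0(\Var_k)[[z]]$.

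For a profinite group $\Gamma$, a $\Gamma$-lattice is a free abelian group of finite rank with a continuous action of $\Gamma$. It is a permutation lattice if it has a $\Gamma$-stable basis.

\section{Numerical invariants of lattices}

For $n\geq 1$, let $G_n=\fS_5^n\rtimes\fS_n$. The subgroup $\fA_5^n$ is a minimal normal subgroup with trivial centralizer, so it is contained in every nontrivial normal subgroup of $G_n$. In particular, $G_n$ has no nontrivial normal $2$-subgroup. Call a subgroup of order $5$ \emph{small} if it lies in one of the simple factors of $\fA_5^n$. The small subgroups form a single conjugacy class, which is preserved by all automorphisms of $G_n$.

\begin{construction}
Let $G$ be a group isomorphic to some $G_n$, let $U\subset G$ be a small subgroup, and let $N$ be its normalizer. Conjugation on $U$ defines a surjective character $\theta\colon N\to\F_5^\times$; note that $\theta\neq\theta^{-1}$. For an $N$-lattice $P$, the Tate cohomology group $\widehat H^0(U,P)$ is a finite $\F_5[N]$-module, and we set
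\[
\lambda(P)=[\widehat H^0(U,P):\theta^{-1}]-[\widehat H^0(U,P):\theta],
\]
where the brackets denote Jordan--H\"older multiplicities. This integer is additive in direct sums. For a $G$-lattice $P$, it does not depend on the choice of $U$.
\end{construction}

\begin{lemma}\label{lem:vanishing}
Let $P$ be an $N$-lattice. If $P$ is a permutation lattice, or if $U$ acts trivially on $P$, then $\lambda(P)=0$. In particular, $\lambda$ vanishes on $G$-lattices that are not faithful.
\end{lemma}

\begin{proof}
It suffices to see that $\widehat H^0(U,P)$ has the same composition factors as its dual. If $P=\Z[\Omega]$, then $\widehat H^0(U,P)=\F_5[\Omega^U]$ is self-dual. If $U$ acts trivially, then $\widehat H^0(U,P)=P/5P$. Its Brauer character is the restriction of the character of $P$, which is integer-valued and hence invariant under inversion. The last assertion holds because $U$ lies in every nontrivial normal subgroup of $G$.
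\end{proof}

\begin{definition}
Let $\Gamma$ be a profinite group and $P$ a $\Gamma$-lattice. We set
\[
\nu_n(P)=\sum_H\lambda(P^H),
\]
where $H$ ranges over the open normal subgroups of $\Gamma$ with $\Gamma/H\simeq G_n$, and $P^H$ is viewed as a $\Gamma/H$-lattice.
\end{definition}

\begin{proposition}\label{prop:nu}
Let $P$ be a $\Gamma$-lattice.
\begin{enumerate}
\item\label{item:finite} The sum defining $\nu_n(P)$ has finitely many nonzero terms, and none if $n$ is large.
\item\label{item:inflation} The integer $\nu_n(P)$ is unchanged by inflation along a continuous surjection $\Gamma'\to\Gamma$.
\item\label{item:perm} The function $\nu_n$ is additive in direct sums and vanishes on permutation lattices.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma_0$ be the kernel of the action on $P$. If $H$ does not contain $\Gamma_0$, then $P^H$ is not a faithful $\Gamma/H$-lattice, so $\lambda(P^H)=0$ by Lemma~\ref{lem:vanishing}. Thus $\nu_n(P)$ may be computed over the finite group $\Gamma/\Gamma_0$, which proves \ref{item:finite} and \ref{item:inflation}. Additivity is clear. If $P$ is a permutation lattice, the sums over the $H$-orbits of a stable basis form a stable basis of $P^H$, and we apply Lemma~\ref{lem:vanishing} again.
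\end{proof}

\begin{proposition}[Wreath powers]\label{prop:wreath}
Let $P$ be an $\fS_5$-lattice, and let $P^{(n)}$ denote $P^{\oplus n}$ with its natural action of $G_n$. Then $\nu_n(P^{(n)})=\lambda(P)$, and $\nu_m(P^{(n)})=0$ for $m\neq n$.
\end{proposition}

\begin{proof}
Let $H$ be a nontrivial normal subgroup of $G_n$ with $G_n/H\simeq G_m$. Since $H$ contains $\fA_5^n$, the image of $\fS_5^n$ in $G_m$ is a normal $2$-subgroup, hence trivial. So $H$ contains $\fS_5^n$. The $\fS_5^n$-invariants of $P^{(n)}$ form the permutation lattice $(P^{\fS_5})^{\oplus n}$, so the $H$-invariants also form a permutation lattice and $H$ does not contribute.

The trivial subgroup occurs only for $m=n$, and it contributes $\lambda(P^{(n)})$. Choose $U$ in the first factor. Its normalizer is $N_{\fS_5}(U)\times G_{n-1}$ (with $G_0=1$). Over this group, $P^{(n)}$ is the sum of the first copy of $P$, on which $G_{n-1}$ acts trivially, and of a lattice on which $U$ acts trivially. Lemma~\ref{lem:vanishing} gives $\lambda(P^{(n)})=\lambda(P)$.
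\end{proof}

\begin{proposition}[The norm-one lattice]\label{prop:norm-one}
Let $J=\Z^5/\Z(1,1,1,1,1)$, and let $0\to J\to P'\to P\to 0$ be an exact sequence of $\fS_5$-lattices in which $P'$ is a permutation lattice. Then $\lambda(P)=1$.
\end{proposition}

\begin{proof}
Since $\Z^5$ is a free $\Z[U]$-module, there are $N$-equivariant isomorphisms
\[
\widehat H^0(U,J)\simeq H^1(U,\Z)=0,\qquad H^1(U,J)\simeq H^2(U,\Z)\simeq\Hom(U,\Q/\Z).
\]
The last module is $\F_5$ with $N$ acting by $\theta^{-1}$. As $H^1(U,P')=0$, we get an exact sequence
\[
0\to\widehat H^0(U,P')\to\widehat H^0(U,P)\to\F_5(\theta^{-1})\to 0.
\]
Hence $\lambda(P)=\lambda(P')+1=1$.
\end{proof}

\section{Picard lattices and a motivic measure}

Let $V$ be a smooth projective rationally connected variety over a field $F$. Then $\Pic(\overline V)$ is a $\Gal_F$-lattice, which we call the \emph{Picard lattice} of $V$. Since $H^1(V,\OO)=0$, it is unchanged by extension of the algebraically closed field, and the Picard lattice of a product is the direct sum of those of the factors. If $V$ and $V'$ are birational over $F$, their Picard lattices become isomorphic after adding permutation lattices \cite[Proposition 2.A.1]{CTS1}.

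Let now $Z$ be a variety over an algebraically closed field $k$. There is a unique intermediate field $k\subset F\subset k(Z)$ with the following two properties: $F$ is the function field of a variety that is not uniruled (possibly a point), and $k(Z)$ is the function field of a smooth projective rationally connected $F$-variety $V$. This is the maximal rationally connected fibration, or \emph{MRC fibration}, of $Z$ \cite[Section IV.5]{Kol96}, \cite{GHS}. We set
\[
\nu_n(Z)=\nu_n(\Pic(\overline V)),
\]
which does not depend on the choice of $V$ by Proposition~\ref{prop:nu}\ref{item:perm}.

\begin{theorem}[Additive invariants]\label{thm:additive}
The integer $\nu_n(Z)$ is a stable birational invariant of $Z$, it vanishes for almost all $n$, and
\[
\nu_n(Z\times Z')=\nu_n(Z)+\nu_n(Z').
\]
If $Z$ is rationally connected, then $\nu_n(Z)=0$ for all $n$.
\end{theorem}

\begin{proof}
Birational invariance follows from the uniqueness of the MRC fibration, and the vanishing for large $n$ is Proposition~\ref{prop:nu}\ref{item:finite}. If $Z$ is rationally connected, then $F=k$ has trivial Galois group, so $\nu_n(Z)=0$. Stable birational invariance will therefore follow from additivity.

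Let $(F,V)$ and $(F',V')$ be the MRC fibrations of $Z$ and $Z'$, and let $F''$ be the fraction field of $F\otimes_kF'$. A product of varieties that are not uniruled is not uniruled, so the MRC fibration of $Z\times Z'$ is $(F'',V_{F''}\times V'_{F''})$. Its Picard lattice is $\Pic(\overline V)\oplus\Pic(\overline{V'})$. Since $F''$ is a regular extension of both $F$ and $F'$, the group $\Gal_{F''}$ surjects onto $\Gal_F$ and $\Gal_{F'}$. We conclude by parts \ref{item:inflation} and \ref{item:perm} of Proposition~\ref{prop:nu}.
\end{proof}

Write $\chi(Z)$ for the Euler characteristic of the structure sheaf of a smooth projective model of $Z$. This is a multiplicative stable birational invariant, which takes the same value on $Z$ and on the base of its MRC fibration \cite[Theorem 7.1]{Kol86}.

\begin{definition}
Let $\Lambda=\Z[y_1^{\pm1},y_2^{\pm1},\dotsc]$. We denote by $\mu$ the ring homomorphism
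\[
\K_0(\Var_\C)\to\Z[\SB_\C]\to\Lambda,\qquad\{Z\}\mapsto\chi(Z)\prod_{n\geq 1}y_n^{\nu_n(Z)}.
\]
\end{definition}

\begin{proposition}[Fibrations over a K3 surface]\label{prop:K3}
Let $M$ be a complex projective K3 surface, and let $D\to M$ be a morphism from a smooth projective variety, with rationally connected generic fiber $V$. Suppose that the Picard lattice of $V$ is inflated from an $\fS_5$-lattice $P$ along a surjection $\Gal_{\C(M)}\to\fS_5$. Then $\nu_n(\Sym^nD)=\lambda(P)$, and $\nu_m(\Sym^nD)=0$ for $m\neq n$. Moreover,
\[
\mu(\{\Sym^nD\})=(n+1)y_n^{\lambda(P)}\qquad(n\geq 1).
\]
\end{proposition}

\begin{proof}
Let $F=\C(\Sym^nM)$, and let $E=\C(M\times\Sym^{n-1}M)$, which is an extension of $F$ of degree $n$ containing $\C(M)$. The generic fiber of $\Sym^nD\to\Sym^nM$ is the Weil restriction $\Res_{E/F}(V_E)$, which is smooth, projective, and rationally connected. The variety $\Sym^nM$ is birational to the Hilbert scheme of $n$ points on $M$, which has trivial canonical class and $\chi=n+1$ \cite{Bea}. We have thus found the MRC fibration of $\Sym^nD$, and $\chi(\Sym^nD)=n+1$.

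Let $\widetilde M$ be the normalization of $M$ in the given $\fS_5$-extension of $\C(M)$. Then $\C(\widetilde M^n)$ is Galois over $F$ with group $G_n$, and $E$ is the fixed field of $\fS_5\times G_{n-1}$. The Picard lattice of $V_E$ is $P$, with $\Gal_E$ acting through the first factor of this subgroup. The Picard lattice of the Weil restriction is the induced lattice, so it is inflated from the $G_n$-lattice $P^{(n)}$. The claim now follows from Propositions~\ref{prop:nu}\ref{item:inflation} and~\ref{prop:wreath}.
\end{proof}

\section{Singularities of symmetric powers}

The class of a singular projective variety modulo $\LL$ may differ from its stable birational type. Shein proved that this does not happen for symmetric powers (see \cite[Section 14.5]{HB} and the reference given there). We give a proof in this section.

For a quasi-projective $k$-scheme $A$, a field extension $\kappa/k$, and a finite \'etale $\kappa$-algebra $E$, write $r_E(A)\in\K_0(\Var_\kappa)$ for the class of $\Res_{E/\kappa}(A_E)$.

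\begin{lemma}[Weil restriction modulo $\LL$]\label{lem:weil}
If $[A]\equiv 1$, then $r_E(A)\equiv 1$ for all $\kappa$ and $E$.
\end{lemma}

\begin{proof}
Consider the finite \'etale $\kappa$-scheme of product decompositions of $E$. Each of its points $p$ gives a decomposition $E\otimes\kappa(p)=E'_p\times E''_p$. A partition of a scheme $C$ into locally closed subschemes $C'$ and $C''$ induces a partition of its Weil restriction, whence
\begin{equation}\label{eqn:weil}
r_E(C)=\sum_p r_{E'_p}(C')\,r_{E''_p}(C'').
\end{equation}
Here each term is a class over $\kappa(p)$, regarded as a class over $\kappa$. It follows that $r_E(C)$ depends only on the piecewise isomorphism class of $C$. Since $r_E(\A^1\times B)=\LL^{\dim_\kappa E}r_E(B)$, it also follows that $r_E(C\sqcup(\A^1\times B))\equiv r_E(C)$.

The group $\K_0(\Var_k)$ is the group completion of the monoid of piecewise isomorphism classes. By assumption, there are thus $B$, $B'$, and $C$ such that $A\sqcup C\sqcup(\A^1\times B)$ is piecewise isomorphic to $\Spec k\sqcup C\sqcup(\A^1\times B')$. Hence $r_E(A\sqcup C)\equiv r_E(\Spec k\sqcup C)$. Expand both sides by~\eqref{eqn:weil}. The terms with $E''_p\neq0$ are congruent by induction on $\dim_\kappa E$, and the remaining term gives $r_E(A)\equiv1$.
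\end{proof}

\begin{theorem}[Shein]\label{thm:shein}
Let $Z$ be a smooth projective variety over an algebraically closed field $k$. Then the image of $[\Sym^nZ]$ in $\Z[\SB_k]$ is $\{\Sym^nZ\}$.
\end{theorem}

\begin{proof}
For a variety $Y$, a projective resolution $f\colon\widetilde Y\to Y$, and a point $y\in Y$, let $e(Y,y)$ be the class of $f^{-1}(y)$ in $\K_0(\Var_{\kappa(y)})/\LL$. By weak factorization \cite{AKMW}, it does not depend on $f$, because the fibers of a smooth blowup are projective spaces (cf.\ \cite[Section 4.2]{NS}). It is therefore compatible with extensions of the base field and with \'etale maps. If $Y'\subset Y$ is locally closed and $e(Y,y)$ is the image of a fixed class $c\in\K_0(\Var_k)$ for all $y\in Y'$, then $[f^{-1}(Y')]\equiv c[Y']$, by spreading out and noetherian induction. So it suffices to prove that $e(\Sym^nZ,y)=1$ for all $y$.

Let $d=\dim Z$, and let $A_m$ be the fiber over $m\cdot0$ of a projective resolution of $\Sym^m\A^d_k$. A point $y\in\Sym^nZ$ with residue field $\kappa$ is a cycle $\sum_m m\cdot\Spec E_m$, where the $\Spec E_m$ are disjoint finite reduced subschemes of $Z_\kappa$. Let $z_m\in Z(E_m)$ be the tautological point. The addition map
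\[
\prod_m\Res_{E_m/\kappa}(\Sym^mZ_{E_m})\to\Sym^nZ_\kappa
\]
is \'etale at the rational point $(m\cdot z_m)_m$, since the cycles being added have disjoint geometric supports. \'Etale coordinates centered at the points $z_m$ give an \'etale map from a neighborhood of this point to $\prod_m\Res_{E_m/\kappa}(\Sym^m\A^d_{E_m})$. Products and \'etale Weil restrictions of resolutions are resolutions, so
\begin{equation}\label{eqn:local}
e(\Sym^nZ,y)=\prod_m r_{E_m}(A_m).
\end{equation}

By Lemma~\ref{lem:weil}, it remains to show that $[A_m]\equiv1$, which we do by induction on $m$. Let $Y=\Sym^m\P^d$, and let $\Delta\simeq\P^d$ be its small diagonal. By~\eqref{eqn:local} and the induction hypothesis, $e(Y,y)$ equals $1$ off $\Delta$ and $[A_m]$ on $\Delta$. Hence
\[
[\widetilde Y]\equiv[Y]+[\P^d]([A_m]-1).
\]
Now $[\widetilde Y]\equiv1$ because $Y$ is rational \cite{Mat}. Also $[Y]\equiv1$, by the cell decomposition of $\P^d$ and Totaro's formula $[\Sym^i\A^j]=\LL^{ij}$ \cite[Lemma 4.4]{Got}. So $[A_m]\equiv1$.
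\end{proof}

\section{The motivic volume of symmetric powers}

Let $K=\bigcup_{e\geq1}\C((t^{1/e}))$, with valuation $v$, valuation ring $R$, and maximal ideal $\m$. A subset of the $K$-points of a quasi-projective $K$-scheme is \emph{semi-algebraic} if it is, Zariski-locally, a finite Boolean combination of sets $\{v(f)\leq v(g)\}$ with $f$ and $g$ regular. By Robinson's quantifier elimination, images of semi-algebraic sets under morphisms are semi-algebraic. Let $\K_0(\VF)$ be the Grothendieck ring of semi-algebraic sets, up to bijections with semi-algebraic graph. For a quasi-projective $R$-scheme $\mathcal Y$ and a locally closed subset $Z$ of its special fiber, the \emph{tube} of $Z$ in $\mathcal Y$ is the semi-algebraic set of points of $\mathcal Y(R)$ that reduce into $Z$.

We use the following theorem of Hrushovski and Kazhdan \cite{HK}, in the form given in \cite{NPS}: there is a ring homomorphism
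\[
\Vol\colon\K_0(\VF)\to\K_0(\Var_\C)
\]
sending $[\mathcal Y(R)]$ to $[\mathcal Y_\C]$ whenever $\mathcal Y$ is smooth over $R$. Taking $K$-points defines ring homomorphisms
\[
j\colon\K_0(\Var_K)\to\K_0(\VF),\qquad c\colon\K_0(\Var_\C)\to\K_0(\VF),
\]
and we also write $\Vol$ for $\Vol\circ j$. Note that $\Vol\circ c$ is the identity, as one checks on smooth projective varieties.

A \emph{semistable model} of a smooth projective $K$-variety is a regular flat projective model over some $\C[[t^{1/e}]]$ whose special fiber is a reduced strict normal crossings divisor. Such a model always exists \cite{KKMS}. If $D_i$ are the components of the special fiber and $I$ is a nonempty set of indices, we write $D_I=\bigcap_{i\in I}D_i$ and $D_I^\circ=D_I-\bigcup_{i\notin I}D_i$. The next proposition shows that the usual formula for the volume \cite{NS} already holds in $\K_0(\VF)$.

\begin{proposition}[Semistable relation]\label{prop:semistable}
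Let $\mathcal Y$ be a semistable model of $Y$. Then
\[
j[Y]=c\Bigl(\sum_{I\neq\varnothing}(-1)^{|I|-1}[D_I\times\P^{|I|-1}]\Bigr).
\]
Consequently, $\Vol[Y]$ is the sum in parentheses, and $j=c\circ\Vol$.
\end{proposition}

\begin{proof}
We start with a comparison of tubes. Let $\mathcal U\to\mathcal V\leftarrow\mathcal U'$ be \'etale maps of quasi-projective $R$-schemes, and let $Z\subset\mathcal U_\C$ and $Z'\subset\mathcal U'_\C$ be locally closed subschemes that are isomorphic over $\mathcal V_\C$. Then the tubes of $Z$ and $Z'$ have the same class. Indeed, by Hensel's lemma, the tube of the graph of $Z\simeq Z'$ in $\mathcal U\times_{\mathcal V}\mathcal U'$ is the graph of a bijection between them.

Put $\rho=[R]$, $\omega=[\m]$, and $\varpi=t^{1/e}$. Let $\mathcal S_r=\Spec R[x_0,\dotsc,x_r]/(x_0\dotsm x_r-\varpi)$, and let $\sigma_r$ be the tube of the origin in $\mathcal S_r$. Split $\sigma_{r-1}\times(\m-\{0\})$, with last coordinate $x$, according to whether $x_0/x\in\m$ or $x/x_0\in R$. The two parts are isomorphic to $\sigma_r$ and $\sigma_{r-1}\times(R-\{0\})$. By induction,
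\[
[\sigma_r]=(\omega-\rho)^r.
\]

Let $d=\dim Y$ and $|J|=r+1$. Every point of $D_J^\circ$ has an open neighborhood $\mathcal U$ in $\mathcal Y_R$ with an \'etale map to $\mathcal S_r\times\A^{d-r}$, such that $Z=\mathcal U\cap D_J^\circ$ is the preimage of $\{0\}\times\A^{d-r}_\C$. The scheme $\mathcal S_r\times_R Z_R$ is also \'etale over $\mathcal S_r\times\A^{d-r}$. So for any locally closed $Z'\subset Z$, the class of the tube of $Z'$ in $\mathcal Y_R$ is $[\sigma_r]$ times the class of its tube in $(D_J^\circ)_R$. Summing over a partition of the special fiber into such subsets, we get
\[
j[Y]=\sum_{J\neq\varnothing}[D_J^\circ(R)]\,(\omega-\rho)^{|J|-1}.
\]
The same argument for the smooth proper $R$-scheme $(D_I)_R$, with an affine space in place of $\mathcal S_r$, gives
\[
c[D_I]=\sum_{J\supset I}[D_J^\circ(R)]\,\omega^{|J|-|I|}.
\]
Sorting points by their first homogeneous coordinate of minimal valuation gives $c[\P^{i-1}]=\sum_{a+b=i-1}\rho^a\omega^b$. The formula of the proposition now follows from the identity
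\[
\sum_{\varnothing\neq I\subset J}(-1)^{|I|-1}\omega^{|J|-|I|}\,\frac{\rho^{|I|}-\omega^{|I|}}{\rho-\omega}=(\omega-\rho)^{|J|-1},
\]
which holds for indeterminates $\rho$ and $\omega$ by the binomial theorem. Applying $\Vol$ gives the value of $\Vol[Y]$, so $j$ and $c\circ\Vol$ agree on smooth projective varieties. These generate the group $\K_0(\Var_K)$.
\end{proof}

\begin{theorem}[Volume of symmetric powers]\label{thm:volume}
For every $a\in\K_0(\Var_K)$, we have
\[
\Vol(\zeta_a(z))=\zeta_{\Vol(a)}(z).
\]
\end{theorem}

\begin{proof}
For a semi-algebraic set $S\subset Y(K)$, let $\Sym^nS$ be the image of $S^n$ in $(\Sym^nY)(K)=Y(K)^n/\fS_n$. It is semi-algebraic. A semi-algebraic bijection $S\to S'$ induces a bijection $\Sym^nS\to\Sym^nS'$, whose graph is an image of the $n$th power of the original graph and is therefore semi-algebraic. Similarly, a partition $S=S'\sqcup S''$ induces a semi-algebraic bijection
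\[
\coprod_{p+q=n}\Sym^pS'\times\Sym^qS''\to\Sym^nS.
\]
Thus $\zeta$ is well defined on $\K_0(\VF)$, and it commutes with $j$ and $c$. By Proposition~\ref{prop:semistable},
\[
j(\zeta_a)=\zeta_{j(a)}=\zeta_{c(\Vol a)}=c(\zeta_{\Vol a}).
\]
We conclude by applying $\Vol$.
\end{proof}

\begin{definition}
We set $\Phi=\mu\circ\Vol\colon\K_0(\Var_K)\to\Lambda$. Since $\Phi(\LL)=0$, we also view $\Phi$ as a ring homomorphism $\Z[\SB_K]\to\Lambda$.
\end{definition}

\begin{lemma}\label{lem:nonzero}
For every $K$-variety $Y$, the value of $\Phi(\{Y\})$ at $y_1=y_2=\dotsb=1$ is $\chi(Y)$. In particular, $\Phi(\{Y\})\neq0$ if $Y$ is rationally connected.
\end{lemma}

\begin{proof}
We may assume $Y$ smooth and projective, with a semistable model. By Proposition~\ref{prop:semistable}, the value in question is $\sum_I(-1)^{|I|-1}\chi(D_I,\OO)$. This is the Euler characteristic of the structure sheaf of the special fiber by the Mayer--Vietoris resolution, and it equals $\chi(Y)$ by flatness.
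\end{proof}

\section{A pencil of retract rational varieties}

\begin{construction}\label{cst:pencil}
We work over $k=\overline\Q$. The polynomial $x^5-x$ has four simple critical points with distinct critical values. The Galois group of $x^5-x-s$ over $k(s)$ is thus transitive and generated by transpositions, so it is $\fS_5$. Let $T$ be the norm-one torus of the corresponding quintic extension of $k(s)$. Its character lattice is the lattice $J$ of Proposition~\ref{prop:norm-one}.

Let $V$ be a smooth projective toric compactification of $T$, given by an $\fS_5$-invariant fan \cite{CTHS}. Its Picard lattice $P$ is the quotient by $J$ of the permutation $\fS_5$-lattice of boundary divisors, so
\begin{equation}\label{eqn:lambda}
\lambda(P)=1.
\end{equation}
Choose a smooth projective fivefold $W$ and a morphism $\pi\colon W\to\P^1$ with generic fiber $V$. Since tori are unirational, $W$ is unirational.

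Let $B=(\P^1)^3$, with first projection $u\colon B\to\P^1$. Let $M\subset B$ be a smooth surface of degree $(2,2,2)$, which is a K3 surface. After applying an automorphism of the first factor, we may assume that $u|_M$ and $\pi$ have no common critical value. On $\P^1\times B$, let $f_1$ be an equation of the divisor $s=u$, of degree $(1,1,0,0)$, and let $f_2$ be an equation of $\P^1\times M$, of degree $(0,2,2,2)$. We use the same names for their pullbacks to $W\times B$. Their zero loci there are
\[
D_1\simeq W\times(\P^1)^2,\qquad D_2=W\times M,\qquad D_{12}=D_1\cap D_2=W\times_{\P^1}M.
\]
The scheme $D_{12}$ is smooth by the condition on critical values, so $D_1$ and $D_2$ meet transversally. It is integral, being flat over $M$ with geometrically integral generic fiber. By Bertini's theorem, we can choose a form $h$ of degree $(1,3,2,2)$ on $\P^1\times B$ that cuts out a smooth divisor on $D_{12}$. For an element $\tau$ of a field containing $k$, we set
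\[
X_\tau=\{f_1f_2+\tau h=0\}\subset W\times B.
\]
\end{construction}

From now on we extend scalars to $\C$, and we consider $X_t$ over the Puiseux field $K$.

\begin{proposition}[Degeneration]\label{prop:degeneration}
The scheme $X_t$ is a smooth projective variety of dimension $7$, and
\[
\Vol[X_t]=[D_1']+[D_2]-[D_{12}\times\P^1],
\]
where $D_1'$ is the blowup of $D_1$ along $f_2=h=0$.
\end{proposition}

\begin{proof}
Over $\C[[t]]$, let $\mathcal X$ be the closed subscheme of the $\P^1$-bundle $\P(\OO\oplus\OO(D_1))$ over $W\times B$ given in local homogeneous coordinates $[a:b]$ by
\[
af_1=bt,\qquad bf_2+ah=0.
\]
Its generic fiber maps isomorphically onto the hypersurface $f_1f_2+th=0$. Its special fiber is the union of $\{f_1=0\}\simeq D_1'$ and $\{a=0\}\simeq D_2$, which meet along $D_{12}$.

On the chart $a=1$, the special fiber is the hypersurface $bf_2+h=0$ in $D_1\times\A^1$. It is smooth: where $f_2\neq0$ the derivative in $b$ is nonzero, and where $f_2=0$ the differential of $bf_2+h$ restricts to $dh\neq0$ along $D_{12}$. On the chart $b=1$, the equations read $t=af_1$ and $f_2+ah=0$. Near a point with $a=0$ and $f_1\neq0$, the special fiber is the smooth scheme $a=f_2=0$. So $\mathcal X$ is smooth over $\C[[t]]$ at all these points. At a point with $a=f_1=0$, the functions $a$, $f_1$, and $f_2+ah$ have independent differentials on $W\times B\times\A^1$. There $\mathcal X$ is regular, and $t=af_1$ with $a$ and $f_1$ part of a regular system of parameters.

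Thus $\mathcal X$ is regular and flat, and its special fiber is a reduced connected strict normal crossings divisor. Its generic fiber is therefore smooth and geometrically connected, and the formula follows from Proposition~\ref{prop:semistable}.
\end{proof}

\begin{proposition}\label{prop:retract}
The variety $X_t$ is retract rational.
\end{proposition}

\begin{proof}
Let $S\subset(\P^1\times B)_K$ be the hypersurface $f_1f_2+th=0$, so that $X_t=W\times_{\P^1}S$. Since $\pi$ is faithfully flat and $X_t$ is integral, $S$ is integral. It has degree one in $s$, so it is birational to $B$ and hence rational. It is not a fiber of the first projection, so it dominates $\P^1$. Therefore $K(X_t)$ is the function field of the torus $T_{K(S)}$ over the purely transcendental extension $K(S)$ of $K$.

The norm-one torus of an extension of prime degree is retract rational \cite[Propositions 7.4 and 9.1]{CTS2}, and it remains so after extension of scalars. Finally, retract rationality is transitive in towers of extensions of an infinite field \cite{Kan}.
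\end{proof}

\begin{lemma}\label{lem:sym-retract}
The symmetric powers of a retract rational variety over an algebraically closed field are retract rational.
\end{lemma}

\begin{proof}
Let $i\colon U\to U'$ and $r\colon U'\to U$ satisfy $r\circ i=\mathrm{id}$, with $U'$ open in $\A^d$. We may assume that $\dim U>0$ and that the first coordinate is not constant on $U$. Let $U'_n\subset\Sym^nU'$ be the locus of cycles consisting of $n$ points with distinct first coordinates. By Lagrange interpolation, $U'_n$ is isomorphic to an open subset of $\A^{nd}$. Its preimage $U_n$ in $\Sym^nU$ is nonempty, and the identity of $U_n$ factors through $U'_n\cap(\Sym^nr)^{-1}(U_n)$.
\end{proof}

\section{Independence of symmetric powers}

\begin{proposition}[The specialized zeta function]\label{prop:zeta}
Let $c_n=\Phi([\Sym^nX_t])=\Phi(\{\Sym^nX_t\})$. Then
\[
\sum_{n\geq0}c_nz^n=(1-z)^{-3}\Bigl(1+\sum_{n\geq 1}(n+1)y_nz^n\Bigr)^{-1}.
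\]
For $n\geq1$, we have $c_n=d_n-(n+1)y_n$, where $d_n$ is a nonzero element of $\Z[y_1,\dotsc,y_{n-1}]$.
\end{proposition}

\begin{proof}
The two descriptions of $c_n$ agree by Theorem~\ref{thm:shein}. By Theorem~\ref{thm:volume} and Proposition~\ref{prop:degeneration},
\[
\Vol(\zeta_{X_t})=\zeta_{D_1'}\cdot\zeta_{D_2}\cdot\zeta_{D_{12}\times\P^1}^{-1}.
\]
By Theorem~\ref{thm:shein}, the image under $\mu$ of each factor can be computed from stable birational types.

The symmetric powers of $D_1'$ are unirational, so $\mu(\zeta_{D_1'})=(1-z)^{-1}$. The other two varieties are fibered over $M$. The generic fiber of $u\colon M\to\P^1$ is a smooth curve of degree $(2,2)$, so $\C(M)$ is a regular extension of $\C(u)$, and $x^5-x-u$ has Galois group $\fS_5$ over $\C(M)$. The Picard lattices of the generic fibers of $D_2$ and $D_{12}\times\P^1$ are inflated from this quotient: they are the trivial lattice $\Pic(W)$ and the lattice $P\oplus\Z$. By Proposition~\ref{prop:K3} and~\eqref{eqn:lambda},
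\[
\mu(\zeta_{D_2})=\sum_{n\geq0}(n+1)z^n=(1-z)^{-2},\qquad\mu(\zeta_{D_{12}\times\P^1})=1+\sum_{n\geq1}(n+1)y_nz^n.
\]
This proves the formula. Comparing coefficients shows that $d_n=c_n+(n+1)y_n$ lies in $\Z[y_1,\dotsc,y_{n-1}]$. When all $y_i$ are set to $1$, the series becomes $(1-z)^{-1}$ and $d_n$ becomes $n+2$, so $d_n\neq0$.
\end{proof}

Let $\tau\in\C$ be transcendental. The fields $K$ and $\C$ are algebraically closed of the same transcendence degree over $\overline\Q$, so there is a $\overline\Q$-isomorphism $K\simeq\C$ sending $t$ to $\tau$. It carries $X_t$ to $X_\tau$. It is therefore enough to prove the following statements for $X_t$ over $K$.

\begin{theorem}[Algebraic independence]\label{thm:independence}
For every transcendental $\tau\in\C$, the variety $X_\tau$ is smooth and projective of dimension $7$, all its symmetric powers are retract rational, and the classes $[\Sym^nX_\tau]$, $n\geq1$, are algebraically independent over $\Z$ in $\K_0(\Var_\C)/\LL$.
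\end{theorem}

\begin{proof}
The first two assertions follow from Propositions~\ref{prop:degeneration} and~\ref{prop:retract} and Lemma~\ref{lem:sym-retract}. By Proposition~\ref{prop:zeta} and induction, $\Q[c_1,\dotsc,c_n]=\Q[y_1,\dotsc,y_n]$ for every $n$. So the $c_n$ are algebraically independent, and hence so are their preimages under $\Phi$.
\end{proof}

\begin{corollary}[Irrationality]\label{cor:irrational}
For every transcendental $\tau\in\C$, there is a ring homomorphism from $\K_0(\Var_\C)/\LL$ to $\Q(y_1,y_2,\dotsc)$ which takes $\zeta_{X_\tau}(z)$ to a power series that is not algebraic over $\Q(y_1,y_2,\dotsc)(z)$.
\end{corollary}

\begin{proof}
A polynomial equation for $\sum_nc_nz^n$ would be defined over $F(z)$ for some finitely generated field $F$. By Puiseux's theorem, all $c_n$ would then be algebraic over $F$, contradicting their algebraic independence.
\end{proof}

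We turn to Theorem~\ref{intro:cancel}. The auxiliary factor $Y$ cannot simply be cancelled after applying $\Phi$, because $\Phi(\{Y\})$ may vanish, as it does for an elliptic curve. We replace it by the fibers of its MRC fibration.

\begin{proposition}[Cancellation]\label{prop:cancel}
Let $A$ and $A'$ be rationally connected $K$-varieties. If $A\times Y$ and $A'\times Y$ are stably birational for some $K$-variety $Y$, then $\Phi(\{A\})$ and $\Phi(\{A'\})$ differ by a unit of $\Lambda$.
\end{proposition}

\begin{proof}
We may assume that the three varieties are smooth and projective. They descend, together with the stable birational equivalence, to a countable algebraically closed subfield $k_0\subset K$. Let $(F,V)$ be the MRC fibration of $Y$ over $k_0$. The MRC fibrations of $A\times Y\times\P^r$ and $A'\times Y\times\P^{r'}$ both have base field $F$. By their uniqueness, there is a $k_0$-automorphism $\sigma$ of $F$ such that $A_F\times V$ and $A'_F\times(V\otimes_{F,\sigma}F)$ are stably birational over $F$.

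Since $K$ has infinite transcendence degree over $k_0$, there is a $k_0$-embedding $\iota\colon F\to K$. For $i\in\Z$, let $V_i$ be the base change of $V$ along $\iota\circ\sigma^i$. Then $A\times V_i$ and $A'\times V_{i+1}$ are stably birational over $K$, so
\[
\Phi(\{A\})\,\Phi(\{V_i\})=\Phi(\{A'\})\,\Phi(\{V_{i+1}\})\qquad\text{for all $i\in\Z$.}
\]
All four factors are nonzero by Lemma~\ref{lem:nonzero}. Let $p$ be a prime element of the factorial ring $\Lambda$. The $p$-adic valuations of the $\Phi(\{V_i\})$ form an arithmetic progression of nonnegative integers indexed by $\Z$, which must be constant. Hence $\Phi(\{A\})$ and $\Phi(\{A'\})$ have the same $p$-adic valuation for every $p$.
\end{proof}

\begin{theorem}[Independence up to cancellation]\label{thm:cancellation}
For every transcendental $\tau\in\C$, the classes $\{\Sym^nX_\tau\}$, $n\geq1$, freely generate a free abelian subgroup of the group completion of $\SB_\C$.
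\end{theorem}

\begin{proof}
Suppose that $Y\times\prod_n(\Sym^nX_t)^{a_n}$ and $Y\times\prod_n(\Sym^nX_t)^{b_n}$ are stably birational. By Proposition~\ref{prop:cancel}, the element $\prod_nc_n^{a_n-b_n}$ of the fraction field of $\Lambda$ is a unit of $\Lambda$.

For a nonzero $f\in\Lambda$, let $w_n(f)$ be the difference between the largest and the smallest exponent of $y_n$ in $f$. This function takes products to sums and vanishes on units. By Proposition~\ref{prop:zeta}, $w_n(c_n)=1$ and $w_n(c_m)=0$ for $m<n$. If $n$ were the largest index with $a_n\neq b_n$, applying $w_n$ would give $a_n-b_n=0$, a contradiction.
\end{proof}

\end{document}
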